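\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\m{\mathfrak m}
\def\urad{u_{\mathrm{rad}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for mKdV]{Soliton resolution for the modified KdV equation with slowly decaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We use a maximum principle for the Lax pair to describe, in $L^2$ and for large times, the real solutions of the focusing mKdV equation with data in $L^2(\log^{\kappa}(2+|x|)\,dx)$, $\kappa>2$. No smallness, smoothness or spectral condition is imposed. The radiation obeys the Zakharov--Manakov formula. The rest of the solution resolves into solitons and breathers if and only if the reciprocal of the transmission coefficient has no singular inner factor. The exponent $2$ cannot be lowered.
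\end{abstract}

\maketitle

\section{Introduction}

We study real solutions of the focusing modified Korteweg--de Vries equation (mKdV),
\begin{equation}\label{mkdv}
\partial_tu+\partial_x^3u+6u^2\partial_xu=0,\qquad u(x,0)=u_0(x).
\end{equation}
Multiplying $u$ by $\sqrt2$ turns the nonlinearity into $\partial_x(u^3)$. Kenig, Ponce and Vega \cite{KPV} solved \eqref{mkdv} locally in $H^{1/4}$, and Guo \cite{Guo} and Kishimoto \cite{Kish} showed that these solutions are global. Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} proved that the flow on the Schwartz class extends to a continuous map $\R\times H^s\to H^s$ for every $s>-\frac12$. A solution will always mean an orbit of this flow in $L^2$.

Kato \cite{Ka} showed that polynomial decay persists for smooth enough solutions. Nahas \cite{N} extended this to fractional weights, the main case being $H^{1/4}\cap L^2(|x|^{1/4}dx)$; see also \cite{FLP,ILP}. Weighted spaces are also the usual setting for long time asymptotics, but that theory has needed much more decay than these persistence results provide. Our aim is to find the asymptotics under a minimal decay assumption.

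The answer is given in terms of the Zakharov--Shabat system \cite{ZS,W}. Put $\sigma_3=\operatorname{diag}(1,-1)$ and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $z$ in the upper half plane $\C_+$, let $M(x,t;z)$ be the matrix with columns $m^-,m^+$ determined by
\begin{equation}\label{zs}
\partial_xM=-iz[\sigma_3,M]+uJM,\quad
\lim_{x\to-\infty}m^-=\begin{pmatrix}1\\0\end{pmatrix},\quad
\lim_{x\to+\infty}m^+=\begin{pmatrix}0\\1\end{pmatrix}.
\end{equation}
The function $a(z)=\det M$ does not depend on $(x,t)$. It is holomorphic and bounded by $1$, and its canonical factorization is
\begin{equation}\label{fact}
a(z)=\prod_j\frac{z-z_j}{z-\bar z_j}\,\exp\Big(i\int_\R\frac{\nu(s)\,ds+d\mu_{s}(s)}{s-z}\Big),
\qquad \nu=\frac1\pi\log\frac1{|a|}.
\end{equation}
The zeros are repeated according to multiplicity, and $\mu_s\ge0$ is a singular measure. The measure
\[
\m=4\sum_j(\Im z_j)\,\delta_{z_j}+2\nu\,ds+2\mu_s
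\]
on $\overline{\C_+}$ has total mass $\|u_0\|_2^2$. Let $\varrho=\varrho_d+\varrho_{ac}+\varrho_s$ be its image, term by term, under the velocity map
\[
V(z)=4(\Im z)^2-12(\Re z)^2 .
\]
Our first result locates the mass of the solution. It needs no decay.

\begin{thm}\label{weak}
Let $u_0\in L^2$. For every bounded continuous function $h$,
\[
\lim_{t\to+\infty}\int_\R h(x/t)\,u^2(x,t)\,dx=\int_\R h\,d\varrho .
\]
\end{thm}

In particular the weighted norms of \cite{N} satisfy
\[
\liminf_{t\to+\infty}t^{-s}\int|x|^su^2\,dx\ge\int|v|^s\,d\varrho(v).
\]

Much more is known for well localized data. Formulas for the radiation of integrable equations go back to Zakharov and Manakov \cite{ZM}. Deift and Zhou \cite{DZ} proved them for Schwartz solutions of the defocusing mKdV equation. Small localized solutions were treated without inverse scattering in \cite{HN,GPR,HG}. The closest result to ours is that of Chen and Liu \cite{CL}, who proved soliton resolution for \eqref{mkdv} with generic data in weighted Sobolev spaces contained in $L^1$. There $a$ has finitely many zeros, all simple and none real. Analogous results for the cubic NLS are in \cite{CP,BJM}. To our knowledge, no result of this kind reaches the spaces $L^2(|x|^s dx)$ with $s<1$, or allows the zeros of $a$ to be arbitrary. Such zeros can accumulate on $\R$ even for Schwartz potentials \cite{Z}.

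We assume only that
\begin{equation}\label{decay}
\int_\R\log^\kappa(2+|x|)\,u_0^2(x)\,dx<\infty .
\end{equation}
Define the radiation by $\urad=0$ for $x\ge0$ and, for $x<0$,
\begin{equation}\label{rad}
\urad(x,t)=\sqrt{\frac{\nu(\xi)}{3\xi t}}\,\cos\big(16t\xi^3+\nu(\xi)\log t+\phi(\xi)\big),
\qquad \xi=\sqrt{\frac{-x}{12t}},
\end{equation}
where the phase $\phi$ is given by \eqref{phi} below. For $\varepsilon>0$ and $v\in\R$, let $S_v^\varepsilon$ be the multisoliton whose eigenvalues are the $z_j$ with $\Im z_j\ge\varepsilon$ and $V(z_j)=v$. Its norming constants are specified in Section 4. For each $\varepsilon$ only finitely many $S_v^\varepsilon$ are nonzero. A simple imaginary zero gives a soliton, and a simple pair $z_j,-\bar z_j$ gives a breather. The following is our main result.

\begin{thm}\label{main}
Suppose that \eqref{decay} holds for some $\kappa>2$.
\begin{enumerate}
\item[(i)] For every bounded continuous function $h$,
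\[
\lim_{t\to+\infty}\int_\R h(x/t)\,(u-\urad)^2\,dx=\int_\R h\,d(\varrho_d+\varrho_s).
\]
\item[(ii)] The resolution
\begin{equation}\label{res}
\lim_{\varepsilon\to0}\ \limsup_{t\to+\infty}\Big\|u(t)-\urad(t)-\sum_vS_v^\varepsilon(t)\Big\|_2=0
\end{equation}
holds if and only if $\mu_s=0$.
\item[(iii)] The data with $\mu_s=0$ form a dense $G_\delta$ subset of the space \eqref{decay}. This set contains all compactly supported data.
\end{enumerate}
\end{thm}

This covers $L^2\cap L^2(|x|^s dx)$ for every $s>0$. Since $\varrho_d+\varrho_s$ is singular, (i) says that \eqref{rad} describes every such solution, apart from mass that concentrates on a null set of velocities. Infinitely many solitons, multiple eigenvalues, equal velocities and real zeros of $a$ are all allowed. If $a$ has finitely many zeros in $\C_+$, the limit in $\varepsilon$ is not needed. The two conditions in the theorem cannot be removed.

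\begin{thm}\label{sharp}
\begin{enumerate}
\item[(i)] There is a $u_0$ that lies in $L^1$ and in every $H^s$, satisfies \eqref{decay} for every $\kappa<2$, and has $\varrho_d=\varrho_s=0$, but for which no measurable $\phi$ gives $\|u(t)-\urad(t)\|_2\to0$.
\item[(ii)] There is a $u_0$ that lies in $H^1\cap L^2(|x|^s dx)$ for every $0<s<\frac12$, and for which $a(z)=e^{-2i/z}$. This solution is nonzero, while $\urad$ and all the $S_v^\varepsilon$ vanish.
\end{enumerate}
\end{thm}

We leave the case $\kappa=2$ open. Unlike the works cited above, we obtain no pointwise asymptotics and no rates.

The difficulty is that under \eqref{decay} the reflection coefficient need not be bounded or continuous. The usual analysis of the Riemann--Hilbert problem is therefore unavailable. We do not solve that problem, and rely instead on the a priori bound $|m^\pm|\le1$. A maximum principle gives the limit of $M$ along $x=vt$ for fixed $z$. Near a stationary point $\xi$, the quotient of $M$ by an explicit model is bounded and has a small jump across $\R$. Cauchy's formula then carries the limit from $|z-\xi|\approx1$ down to $|z-\xi|\approx t^{-1/2}$, and this determines $u$ weakly. Conservation of mass makes the convergence strong.

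The model is the parabolic cylinder parametrix of Its \cite{I} and Deift and Zhou \cite{DZ}. The entire fundamental matrix of the Lax pair, to which we apply the maximum principle, is also the basis of the transform of Bilman and Miller \cite{BM}. Our handling of $L^2$ potentials follows the ideas of nonlinear Fourier analysis \cite{Ts}. The example in Theorem \ref{sharp}(ii) is a limit of multiple-pole solitons of the kind studied in \cite{BB,BLM}.

Theorem \ref{weak} is proved in Section 2, and the radiation is computed in Section 3. Section 4 contains the proofs of Theorems \ref{main} and \ref{sharp}. The facts we need about \eqref{zs} for $L^2$ potentials are proved in Appendix A.

Throughout, $A\lesssim B$ means $A\le CB$ for a constant $C$. Vectors carry the Euclidean norm and matrices the operator norm. The scalar product of $L^2(\R)$ is $\langle\cdot,\cdot\rangle$, and $\hat g(k)=\int e^{-ikx}g\,dx$. We put
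\[
\theta=zx+4z^3t,\qquad\text{so that}\qquad \Im\theta=(\Im z)\,(x-V(z)t).
\]

\section{Weak Resolution Result}

For a Borel set $K\subset\overline{\C_+}$, let $a_K$ be the expression \eqref{fact} with the product and the integral restricted to $K$. Thus $|a|\le|a_K|\le1$.

\begin{lemm}\label{basic}
Let $u_0\in L^2$.
\begin{enumerate}
\item[(a)] The functions $m^\pm$ are holomorphic in $\C_+$, and $0<|m^\pm|\le1$. They depend continuously on $u(t)\in L^2$, locally uniformly in $z$, and $M(-\bar z)=\overline{M(z)}$. If $\eta=\Im z$, then $|m_2^-|+|m_1^+|\le\eta^{-1/2}\|u_0\|_2$ and
\begin{equation}\label{half}
2\eta|1-m_1^-|\le\int_{-\infty}^xu^2,\qquad 2\eta|1-m_2^+|\le\int_x^\infty u^2 .
\end{equation}
\item[(b)] The function $a$ is independent of $(x,t)$, it has the form \eqref{fact}, and $\m(\overline{\C_+})=\|u_0\|_2^2$. Moreover,
\begin{equation}\label{trace}
\lim_{\eta\to\infty}2\eta(1-a_K(i\eta))=\m(K),\qquad
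\int_\R\log\frac1{|a(s+i\eta)|}\,ds\le\frac\pi2\|u_0\|_2^2 .
\end{equation}
\item[(c)] There is a function $b$ on $\R$ with $|a|^2+|b|^2=1$ such that, for every $(x,t)$, the boundary values satisfy
\begin{equation}\label{jump}
|m^\pm|=1,\qquad m^-=a\,J\overline{m^+}+be^{2i\theta}m^+\qquad\text{a.e. on }\R .
\end{equation}
The map $u_0\mapsto(a,b)$ is continuous from $L^2$ to $L^2_{loc}$.
\item[(d)] Given $x_0,x,t$, there is an entire matrix function $\Phi$, unitary on $\R$, such that in $\C_+$
\begin{equation}\label{Phi}
M(x,t)\,e^{-i(\theta-zx_0)\sigma_3}=\Phi\,M(x_0,0).
\end{equation}
\item[(e)] If \eqref{decay} holds with $\kappa>0$, then for each bounded interval $I$ and $|h|\le\frac12$,
\begin{equation}\label{mod}
\|(a,b)(\cdot+h)-(a,b)\|_{L^2(I)}\lesssim\big|\log|h|\big|^{-\kappa/2}.
\end{equation}
\end{enumerate}
\end{lemm}

The proof is deferred to Appendix A. For a velocity $v$, we write
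\[
\delta_-=a_{\{V<v\}},\qquad \delta_+=a_{\{V>v\}} .
\]
The next lemma says that $m^-$, which depends only on the part of $u$ to the left of $x$, eventually contains the whole factor of $a$ that travels more slowly than $x$.

\begin{lemm}\label{macro}
Let $t_n\to\infty$ and $x_n/t_n\to v$. Suppose that $m^\pm(x_n,t_n)\to m_\infty^\pm$ locally uniformly in $\C_+$. Then
\begin{equation}\label{divis}
|m_\infty^-|\le|\delta_-|,\qquad |m_\infty^+|\le|\delta_+| .
\end{equation}
If $\varrho(\{v\})=0$, then $M(x,t)\to\operatorname{diag}(\delta_-,\delta_+)$ in $\C_+$ as $t\to\infty$ and $x/t\to v$.
\end{lemm}

\begin{proof}
Fix $x_0$ and write $m_0^\pm=m^\pm(x_0,0)$. Let $\theta_n$ and $\Phi_n$ be the values of $\theta-zx_0$ and $\Phi$ at $(x_n,t_n)$, and set $G_n=e^{i\theta_n}\Phi_n$. We multiply \eqref{Phi} by the adjugate of $M(x_0,0)$ and obtain
\[
aG_n=m^-(x_n,t_n)\,(Jm_0^+)^T-e^{2i\theta_n}\,m^+(x_n,t_n)\,(Jm_0^-)^T .
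\]
Let $\Omega=\{z\in\C:V(z)<v\}$. On the upper half of any compact subset of $\Omega$ we have $\Im\theta_n\ge ct_n\Im z$ for large $n$, with $c>0$. There $\|G_n\|\le2/|a|$, and
\[
aG_n\to F:=m_\infty^-(Jm_0^+)^T\qquad\text{in }\Omega\cap\C_+ .
\]

Let $h_n=\log^+\|G_n\|$ in $\C_+$ and $h_n=0$ elsewhere. Since $\|G_n\|=1$ on $\R$, the function $h_n$ is continuous and subharmonic in $\C$. By \eqref{trace} the sequence $h_n$ is bounded in $L^1_{loc}(\Omega)$, so the mean value inequality bounds it locally uniformly in $\Omega$. Hence $F/a$ is holomorphic in $\Omega\cap\C_+$. On a half disc centered at a point of $\Omega\cap\R$, we compare $h_n$ with the harmonic measure of the arc. This gives $h_n\lesssim\Im z$ near the center, uniformly in $n$. Therefore $\limsup\|F/a\|\le1$ at every point of $\Omega\cap\R$.

Now let $K\subset\Omega\cap\overline{\C_+}$ be compact. The function $F/a_K$ is holomorphic in $\C_+$. Its norm has upper limit at most $1$ on $\Omega\cap\R$, because $|a_K|\ge|a|$. The same is true at the other real points and at infinity, because there $|a_K|\to1$, and $\|F\|\le1$. By the maximum principle,
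\[
|m_\infty^-|\,|m_0^+|=\|F\|\le|a_K| .
\]
We let $K$ increase to $\{V<v\}$. Then we let $x_0\to+\infty$, so that $|m_0^+|\to1$. This gives the first bound in \eqref{divis}. For the second we use $e^{-i\theta_n}\Phi_n$ in $\{V>v\}$ and let $x_0\to-\infty$.

If $\varrho(\{v\})=0$, then $a=\delta_-\delta_+$. The holomorphic vectors $m_\infty^-/\delta_-$ and $m_\infty^+/\delta_+$ have norm at most $1$, and their determinant is $1$. So they have norm $1$ everywhere, and hence are constant. Lemma \ref{basic}(a) identifies the constants as $z\to i\infty$. The last assertion now follows from Montel's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Let $\varrho(\{v\})=0$. By \eqref{half} and Lemma \ref{macro},
\[
\liminf_{t\to\infty}\int_{-\infty}^{vt}u^2\,dx\ge2\eta|1-\delta_-(i\eta)| .
\]
By \eqref{trace}, the right side tends to $\varrho((-\infty,v))$ as $\eta\to\infty$. In the same way $\liminf\int_{vt}^\infty u^2\ge\varrho((v,\infty))$. The two integrals add up to $\|u_0\|_2^2=\varrho(\R)$, so both converge to these lower bounds. This is the convergence of distribution functions, which is equivalent to the theorem.
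\end{proof}

\section{Estimating the Radiation}

In this section \eqref{decay} holds with $\kappa>2$. We start with the model, in which the coefficients of \eqref{jump} are constant and the phase is quadratic.

\begin{lemm}\label{model}
Let $\nu>0$. There are entire vector functions $n^\pm(\zeta)$, bounded in $\overline{\C_+}$, such that on $\R$
\begin{equation}\label{njump}
|n^+|=1,\qquad n^-=e^{-\pi\nu}J\overline{n^+}+b_0e^{i\zeta^2/2}n^+,\qquad
b_0=\frac{\sqrt{2\pi}\,e^{-\pi\nu/2+i\pi/4}}{\sqrt\nu\,\Gamma(i\nu)} .
\end{equation}
Here $|b_0|^2=1-e^{-2\pi\nu}$. Also $(n_1^-)'=\sqrt\nu\,n_2^-$. As $\zeta\to\infty$ with $\frac\pi4\le\arg\zeta\le\frac{3\pi}4$, the function $n_2^-$ is eventually nonzero, and
\begin{equation}\label{nasym}
(n^-,n^+)=\operatorname{diag}(e^{-\pi\nu}\zeta^{-i\nu},\zeta^{i\nu})+o(1).
\end{equation}
\end{lemm}

\begin{proof}
Let $D_\lambda$ be the parabolic cylinder function \cite[Ch.~16]{WW}. With $Z=e^{-3\pi i/4}\zeta$, put
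\[
n^-=e^{\frac{Z^2-\pi\nu}4}\begin{pmatrix}D_{-i\nu}(Z)\\ \sqrt\nu\,e^{\frac{3\pi i}4}D_{-i\nu-1}(Z)\end{pmatrix},\quad
n^+=e^{\frac{-Z^2-\pi\nu}4}\begin{pmatrix}-\sqrt\nu\,e^{\frac{\pi i}4}D_{i\nu-1}(iZ)\\ D_{i\nu}(iZ)\end{pmatrix}.
\]
In closed subsectors of $|\arg Z|<\frac{3\pi}4$ one has $e^{Z^2/4}D_\lambda(Z)=Z^\lambda(1+O(Z^{-2}))$. Near the two edges there is an additional term $O(|Z^{-\lambda-1}e^{Z^2/2}|)$. This gives the boundedness, \eqref{nasym}, and the nonvanishing of $n_2^-$. It also shows that $|n^+|\to1$ as $\zeta\to+\infty$.

The recurrences $D_\lambda'+\frac Z2D_\lambda=\lambda D_{\lambda-1}$ and $D_{\lambda-1}'-\frac Z2D_{\lambda-1}=-D_\lambda$ show that $e^{\pm i\zeta^2/4}n^\pm$ solve
\[
\psi'=\big(-\tfrac{i\zeta}2\sigma_3+\sqrt\nu J\big)\psi .
\]
This gives the formula for $(n_1^-)'$. On $\R$ the system preserves $|\psi|$ and is invariant under $\psi\mapsto J\bar\psi$. So $|n^+|=1$, and it suffices to check the first component of the relation in \eqref{njump}. That component is the case $\lambda=-i\nu$ of the connection formula
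\[
D_\lambda(Z)=e^{-i\pi\lambda}D_\lambda(-Z)+\frac{\sqrt{2\pi}}{\Gamma(-\lambda)}e^{-i\pi(\lambda+1)/2}D_{-\lambda-1}(iZ).
\]
The value of $|b_0|$ follows from $|\Gamma(i\nu)|^2=\pi/(\nu\sinh\pi\nu)$.
\end{proof}

From now on $v<0$ and $\xi>0$ are related by $v=-12\xi^2$, and likewise $v'$ and $\xi'$. We say that $\xi$ is \textbf{regular} if the following hold: $\varrho(\{v\})=0$; $a(\xi+i\eta)\to a(\xi)$ as $\eta\downarrow0$; $|a(\xi)|^2=1-|b(\xi)|^2\in(0,1)$; and
\begin{equation}\label{dini}
\int_{|s-\xi|<1/2}\frac{\omega(s)}{|s-\xi|}\,ds<\infty,\qquad \omega(s)=|a(s)-a(\xi)|+|b(s)-b(\xi)| .
\end{equation}
Since $\kappa>2$, \eqref{mod} and Fubini's theorem give \eqref{dini} almost everywhere. So almost every $\xi>0$ with $\nu(\xi)>0$ is regular. At a regular point we define
\begin{equation}\label{phi}
\begin{aligned}
d(\xi)&=\lim_{\eta\downarrow0}\,(i\eta)^{-i\nu(\xi)}\,a_{\{V>v\}}(\xi+i\eta),\\
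\phi(\xi)&=\nu(\xi)\log(48\xi)+\frac\pi4-\arg\Gamma(i\nu(\xi))-\arg\frac{b(\xi)}{a(\xi)}-2\arg d(\xi).
\end{aligned}
\end{equation}
Elsewhere we put $\phi=0$. We also write
\[
U_t(v)=\sqrt t\,u(vt,t),\qquad A(v)=\sqrt{\frac{\nu(\xi)}{3\xi}},\qquad \vartheta_t(v)=\nu(\xi)\log t+\phi(\xi).
\]

\begin{lemm}\label{local}
Let $\xi$ be regular. Then the limit $d(\xi)$ exists and has modulus one. With $v'=v+y/\sqrt t$, we have as $t\to\infty$
\begin{equation}\label{avg}
\int_0^1U_t(v')\,e^{-i(16t\xi'^3+\vartheta_t(v))}\,dy=\frac{A(v)}2+o(1)\Big(1+\int_0^1|U_t(v')|\,dy\Big).
\end{equation}
\end{lemm}

\begin{proof}
Let $x=v't$, $\nu=\nu(\xi)$ and $\ell=\sqrt{48\xi t}$. Constants may depend on $\xi$, and $o(1)$ refers to $t\to\infty$, uniformly for $y\in[0,1]$. Define
\[
\zeta(z)=4\sqrt t\,(z-\xi')\sqrt{z+2\xi'},\qquad\text{so that}\qquad 2\theta=-16t\xi'^3+\tfrac12\zeta^2 .
\]
On a small fixed disc about $\xi$, and for large $t$, the map $\zeta$ is conformal and preserves the sign of the imaginary part. Choose numbers $p^\pm$ of modulus one with
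\[
p^-p^+=e^{\pi\nu}a(\xi),\qquad p^-/p^+=e^{-16it\xi'^3}\,b(\xi)/b_0 .
\]
By \eqref{njump}, the columns of $N(z)=(p^-n^-(\zeta),\,p^+n^+(\zeta))$ satisfy \eqref{jump} with the constant coefficients $a(\xi)$, $b(\xi)$. In particular $\det N=a(\xi)$. Hence $E=MN^{-1}$ is holomorphic in the upper half disc, and bounded there uniformly in $t$ and $y$.

\emph{Step 1: $E$ is almost constant near $\xi$.} For real $s$, \eqref{jump} says that
\[
M=\big(J\overline{m^+},\,m^+\big)\begin{pmatrix}a(s)&0\\ b(s)e^{2i\theta}&1\end{pmatrix},
\]
and the first factor lies in $SU(2)$. The matrix $N$ has the same form with $a(\xi)$, $b(\xi)$. So $E(s)$ is within $O(\omega(s))$ of $SU(2)$. We extend $E$ to the lower half disc by $E(z)=J\overline{E(\bar z)}J^{-1}$. The map $X\mapsto J\bar XJ^{-1}$ fixes $SU(2)$, so the jump $[E]$ across $\R$ is $O(\omega)$. For small $\eta>0$ and nonreal $z$ with $|z-\xi|<\sqrt\eta$, Cauchy's formula reads
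\[
2\pi i\,E(z)=\oint_{|w-\xi|=\sqrt\eta}\frac{E(w)}{w-z}\,dw+\int_{\xi-\sqrt\eta}^{\xi+\sqrt\eta}\frac{[E](s)}{s-z}\,ds .
\]
For $0<|\eta'|\le\eta$ we deduce, uniformly in $t$ and $y$, that
\begin{equation}\label{osc}
\|E(\xi+i\eta)-E(\xi+i\eta')\|\lesssim\varpi(\eta):=\sqrt\eta+\int_{|s-\xi|<\sqrt\eta}\frac{\omega(s)}{|s-\xi|}\,ds .
\end{equation}
By \eqref{dini}, $\varpi(\eta)\to0$ as $\eta\to0$.

\emph{Step 2: the value of the constant.} For fixed $\eta$ we have $\zeta(\xi+i\eta)=i\ell\eta(1+O(\eta)+o(1))$. By Lemma \ref{macro} and \eqref{nasym}, the off-diagonal entries of $E(\xi+i\eta)$ are $o(1)$, and
\[
E_{22}(\xi+i\eta)=\overline{p^+}\,\ell^{-i\nu}\,(i\eta)^{-i\nu}\delta_+(\xi+i\eta)+O(\eta)+o(1).
\]
We use \eqref{osc} three times. First we fix $\eta'>0$ and let $t\to\infty$. This gives Cauchy's criterion for the limit $d(\xi)$. Next we take $\eta'=-\eta$, which gives $E_{11}=\overline{E_{22}}+O(\varpi(\eta))$ at $\xi+i\eta$. Since $\det E=a(\xi+i\eta)/a(\xi)\to1$ as $\eta\to0$, we get $|d(\xi)|=1$. Finally we take $\eta'=K/\ell$ with $K>0$ fixed, let $t\to\infty$, and then let $\eta\to0$. The result is
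\begin{equation}\label{Elim}
E(\xi+iK/\ell)=\operatorname{diag}(\bar w,w)+o(1),\qquad w=\overline{p^+}\,\ell^{-i\nu}d(\xi).
\end{equation}

\emph{Step 3: recovering $u$.} The point $z=\xi+iK/\ell$ does not depend on $y$, and there
\[
\zeta(z)=\zeta_y+o(1),\qquad \zeta_y=iK+y/\sqrt{12\xi}.
\]
Fix $K$ so large that $n_2^-(\zeta_y)\ne0$ for $y\in[0,1]$. The unimodular number $c=p^-\bar w$ does not depend on $y$. By \eqref{phi}, $w^2=e^{-i(16t\xi'^3+\vartheta_t(v))}$. The first column of $M=EN$ and \eqref{Elim} give
\[
\bar c\,m_1^-=n_1^-(\zeta_y)+o(1),\qquad \bar c\,m_2^-=w^2n_2^-(\zeta_y)+o(1).
\]
By \eqref{zs}, $\partial_ym_1^-=U_t(v')\,m_2^-$. We multiply this by $\bar c/n_2^-(\zeta_y)$ and integrate over $[0,1]$. The right side becomes $\int_0^1U_t(v')(w^2+o(1))\,dy$. On the left we integrate by parts, replace $\bar c\,m_1^-$ by $n_1^-(\zeta_y)$, and undo the integration by parts. Since $(n_1^-)'=\sqrt\nu\,n_2^-$, we obtain $\sqrt{\nu/(12\xi)}+o(1)$. This is \eqref{avg}.
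\end{proof}

Put $\Theta_t(v)=16t\xi^3+\vartheta_t(v)$, so that $\sqrt t\,\urad(vt,t)=A\cos\Theta_t$ for $v<0$. Since $\nu$ is even, $d\varrho_{ac}=\frac12A^2\,dv$.

\begin{lemm}\label{corr}
For every bounded measurable $h$, both $\int h(x/t)\,u\,\urad\,dx$ and $\int h(x/t)\,\urad^2\,dx$ tend to $\int h\,d\varrho_{ac}$.
\end{lemm}

\begin{proof}
Let $g$ be bounded, and let it vanish outside a set of the form $\{v\in I:0<\nu\le C\}$, where $I\subset(-\infty,0)$ is compact. We claim that for $k=1,2$ the functions $g_t=ge^{-ik\vartheta_t}$ satisfy
\begin{equation}\label{slow}
\int_0^1\|g_t(\cdot+y/\sqrt t)-g_t\|_2^2\,dy\to0 .
\end{equation}
The factor $ge^{-ik\phi}$ is a fixed element of $L^2$, so only $e^{-ik\nu\log t}$ has to be considered. If $g(v)g(v')\ne0$, then $|\nu(\xi)-\nu(\xi')|\lesssim|a(\xi)-a(\xi')|$. By \eqref{mod}, this factor contributes to \eqref{slow} at most a constant times
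\[
(\log t)^2\sqrt t\iint_{v\in I,\ |\xi-\xi'|\lesssim t^{-1/2}}|a(\xi)-a(\xi')|^2\,d\xi\,d\xi'\lesssim(\log t)^{2-\kappa}.
\]
This proves the claim.

We multiply \eqref{avg} by $g(v)$ and integrate in $v$. The factor $o(1)$ in \eqref{avg} is at most $1+A(v)$ in modulus, and $\|U_t\|_2=\|u_0\|_2$. So the error tends to zero, by the Cauchy--Schwarz inequality and dominated convergence. On the left, \eqref{slow} allows us to replace $g_t(v)$ by $g_t(v')$. This gives the first of the limits
\[
\int gU_te^{-i\Theta_t}\,dv\to\frac12\int gA\,dv,\qquad \int ge^{-2i\Theta_t}\,dv\to0 .
\]
The second follows in the same way from $\int_0^1e^{-32it\xi'^3}dy=O(t^{-1/2})$. By density in $L^2$ and $L^1$ respectively, we may take $g=hA$ in the first and $g=hA^2$ in the second. For real $h$, the real parts give the lemma.
\end{proof}

\section{Resolution of mKdV Solutions}

We first recall the multisolitons of \eqref{mkdv}; see \cite{ZS,W} and, for multiple zeros, \cite{WO,KT}.

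\begin{lemm}\label{multi}
Let $B=\prod_{k=1}^n\frac{z-z_k}{z-\bar z_k}$ with $z_k\in\C_+$. Let $\gamma$ be holomorphic and nonzero near the $z_k$. Suppose that both $B$ and $\gamma$ have the symmetry $f(-\bar z)=\overline{f(z)}$. Then \eqref{mkdv} has a real Schwartz solution with $a=B$ for which $(m^--\gamma e^{2i\theta}m^+)/B$ is holomorphic at every $z_k$.
\end{lemm}

This solution comes from $n$ Darboux transformations of zero. Start with $\chi_0=(e^{-i\theta},-\gamma e^{i\theta})^T$. Let $P_k$ be the orthogonal projection onto $\chi_{k-1}(z_k)$, and put
\[
R_k=I-P_k+\frac{z-z_k}{z-\bar z_k}P_k,\qquad \chi_k=\frac{z-\bar z_k}{z-z_k}R_k\chi_{k-1}.
\]
The matrix \eqref{zs} of the solution is then $R_n\cdots R_1$.

Now let $u$ be any solution in $L^2$. Since $m^\pm\ne0$ and $\det M=a$, there is a nonzero holomorphic function $\gamma$ near the zeros of $a$ such that $(m^--\gamma m^+)/a$ is holomorphic at these zeros when $x=t=0$. We may choose it with the symmetry above. By \eqref{Phi}, $(m^--\gamma e^{2i\theta}m^+)/a$ is then holomorphic there for all $(x,t)$.

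For $v\in\R$, let $B_v$ be the Blaschke product of the zeros with $V(z_j)=v$. Let $B_v^\varepsilon$ be its finite subproduct over $\Im z_j\ge\varepsilon$. We define $S_v^\varepsilon$ to be the solution of Lemma \ref{multi} with data $B_v^\varepsilon$ and $\gamma\delta_+/\delta_-$. The mass that it leaves out is
\[
\tau=\tau(v,\varepsilon)=\varrho_d(\{v\})-\|S_v^\varepsilon\|_2^2,
\]
and this tends to $0$ with $\varepsilon$.

\begin{lemm}\label{compare}
Suppose that $\mu_s=0$, $t_n\to\infty$ and $x_n/t_n\to v$. Then every weak $L^2$ limit of $(u-S_v^\varepsilon)(x_n+\cdot,t_n)$ is bounded by $2\tau$ in $L^\infty$.
\end{lemm}

\begin{proof}
Let $N$ be the matrix \eqref{zs} of $S_v^\varepsilon$, and let $\Delta=\operatorname{diag}(\delta_-,\delta_+)$. Along a subsequence, $u$ and $S_v^\varepsilon$, evaluated at $(x_n+y,t_n)$, converge weakly to $q(y)$ and $\tilde q(y)$. By \eqref{zs} and the Arzel\`a--Ascoli theorem, we may also assume that $M$ and $N$ converge to $M_\infty$ and $N_\infty$, locally uniformly in $(y,z)$. These limits solve the differential equation in \eqref{zs} with potentials $q$ and $\tilde q$. Therefore $E=M_\infty\Delta^{-1}N_\infty^{-1}$ satisfies
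\begin{equation}\label{Eode}
\partial_yE=-iz[\sigma_3,E]+qJE-\tilde qEJ .
\end{equation}

Near a zero $z_j$ of $B_v^\varepsilon$ of order $k$, each of $M\Delta^{-1}$ and $N$ is a holomorphic matrix multiplied on the right by
\[
\begin{pmatrix}(z-z_j)^k&0\\ e^{2i\theta}\gamma\delta_+/\delta_-&1\end{pmatrix}.
\]
In the case of $N$ the holomorphic factor is invertible, since $\det N=B_v^\varepsilon$. So $M\Delta^{-1}N^{-1}$ is holomorphic in a fixed disc about $z_j$, and so is its limit $E$.

By Lemma \ref{macro}, $M_\infty\Delta^{-1}$ is holomorphic in $\C_+$, with columns of norm at most $1$. Its determinant is $B_v$, so it is unitary a.e.\ on $\R$. The same holds for $N_\infty$. It follows that $E$ is bounded and holomorphic in $\C_+$, with unitary boundary values. Thus $\|E\|\le1$. Moreover $\det E=B_v/B_v^\varepsilon$, and $E(y,i\eta)\to I$ as $\eta\to\infty$.

Fix $y$ and $\eta$, and let $W$ be the unitary factor in the polar decomposition of $E(i\eta)$. For a unit vector $e$, the function $f=e^*W^*Ee$ is bounded by $1$, and $|f(i\eta)|\ge|\det E(i\eta)|$. The Schwarz--Pick lemma gives
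\[
|f'(i\eta)|\le\frac{1-|\det E(i\eta)|^2}{2\eta}.
\]
The norm of a matrix is at most twice its numerical radius. By \eqref{trace} we get $\|E'(i\eta)\|\le(\tau+o(1))\eta^{-2}$ as $\eta\to\infty$. Integration gives $\|E(i\eta)-I\|\le(\tau+o(1))\eta^{-1}$, uniformly in $y$. We put $z=i\eta$ in \eqref{Eode} and let $\eta\to\infty$ in the sense of distributions. This yields $|q-\tilde q|\le2\tau$.
\end{proof}

If infinitely many zeros share one velocity, we also have to know that $S_v^\varepsilon$ does not spread out as $\varepsilon\to0$.

\begin{lemm}\label{tight}
Given $v$ and $\beta>0$, there is a $\lambda>0$ such that, for all small $\varepsilon$ and all $t$, the function $q=S_v^\varepsilon(t)$ satisfies $\int_{|q|\le\lambda}q^2\le\beta$.
\end{lemm}

\begin{proof}
Choose finitely many disjoint closed discs in $\C_+$, each centered at a zero of $B_v$ and containing no other zero. Let the centers be $z_j$, their multiplicities $k_j$, and the radii $r_j$. We can arrange that
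\[
4\sum k_j(\Im z_j-r_j)\ge\varrho_d(\{v\})-\beta .
\]
For small $\varepsilon$ all the centers are zeros of $B_v^\varepsilon$. On the boundary circles $(\Im z)|B_v^\varepsilon|\ge(\Im z)|B_v|\ge c>0$. Take $\lambda<c/2$, and put $p=q\,1_{|q|\le\lambda}$.

Suppose that the function $a$ of the potential $q-sp$, $0\le s\le1$, vanishes at a point $z$ of one of the circles. Then there is a bounded $\psi\ne0$ with
\[
\psi'+iz\sigma_3\psi-qJ\psi=-spJ\psi .
\]
The operator on the left has no bounded null vector. Its Green's function is formed from the solutions $e^{\pm izx}m^\pm$ for the potential $q$, so it has norm at most $e^{-|x-y|\Im z}/|B_v^\varepsilon(z)|$. Hence $\|\psi\|_\infty\le2\lambda c^{-1}\|\psi\|_\infty$, a contradiction.

By the argument principle, the function $a$ of $q-p$ has $k_j$ zeros in the $j$-th disc. Lemma \ref{basic}(b) now gives $\|q-p\|_2^2\ge\|q\|_2^2-\beta$, which is the claim.
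\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (i), expand the square and apply Theorem \ref{weak} and Lemma \ref{corr}.

We turn to (ii). By Theorem \ref{weak}, the mass of $S_v^\varepsilon$ concentrates at $x=vt+o(t)$. So the $S_v^\varepsilon$ become orthogonal to each other as $t\to\infty$. They also become orthogonal to $\urad$, since $\sqrt t\,|\urad(vt,t)|\le A(v)\in L^2$. In particular,
\[
\lim_{t\to\infty}\Big\|\sum_vS_v^\varepsilon\Big\|_2^2\le\varrho_d(\R),\qquad\text{while}\qquad
\lim_{t\to\infty}\|u-\urad\|_2^2=\varrho_d(\R)+\varrho_s(\R).
\]
Hence \eqref{res} implies $\mu_s=0$.

Conversely, let $\mu_s=0$. The square of the norm in \eqref{res} equals
\[
\sum_v\tau(v,\varepsilon)-2\sum_v\langle u-S_v^\varepsilon,S_v^\varepsilon\rangle+o(1).
\]
The first sum tends to $0$ with $\varepsilon$. In the second, a set of velocities of $\varrho_d$-measure $\beta$ contributes at most $\|u_0\|_2\beta^{1/2}+\beta+o(1)$, by the orthogonality above. So it suffices to show that, for each fixed $v$ and $S=S_v^\varepsilon$,
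\begin{equation}\label{last}
\lim_{\varepsilon\to0}\ \limsup_{t\to\infty}|\langle u-S,S\rangle|=0 .
\end{equation}

Let $\beta$ and $\lambda$ be as in Lemma \ref{tight}. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi(s)=0$ for $|s|\le\lambda/2$, and $\chi(s)=1$ for $|s|\ge\lambda$. Then $g=\chi(S)S$ satisfies
\[
\|S-g\|_2^2\le\beta,\qquad \|g\|_1\le2\|u_0\|_2^2/\lambda .
\]
For fixed $\varepsilon$, conservation of mass and energy bounds $S(t)$ in $H^1$. So the support of $g(t)$ meets a bounded number of intervals $[k,k+1]$, $k\in\mathbb Z$. Each of them carries at least a fixed positive amount of the mass of $S$, and hence lies at $vt+o(t)$. The restrictions of $g$ to these intervals, translated to $[0,1]$, form a precompact subset of $C([0,1])$. Lemma \ref{compare} therefore gives
\[
\limsup_{t\to\infty}|\langle u-S,S\rangle|\le2\|u_0\|_2\,\beta^{1/2}+4\tau(v,\varepsilon)\|u_0\|_2^2/\lambda .
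\]
Letting $\varepsilon\to0$ and then $\beta\to0$ proves \eqref{last}.

Finally we prove (iii). The quantities $\sum\Im z_j$ and $\int\nu$ are lower semicontinuous functions of $u_0\in L^2$, by Lemma \ref{basic}, Hurwitz's theorem and Fatou's lemma. So $\mu_s(\R)$ is upper semicontinuous, and its zero set is a $G_\delta$. Compactly supported data are dense. For such data $a$ is entire, so $\mu_s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Fix $0\le g\in C_0^\infty(-1,1)$ with $\int g=1$. Let $I$ be the interval of velocities given by $\frac14\le\xi\le\frac12$. For a small $c_0>0$, put
\[
\mathcal U=\{f\in C_0^\infty:\|f-c_0g\|_1<c_0^2\}.
\]
By \eqref{volt}, a potential $f\in L^1\cap L^2$ has $|a-1|\le\|f\|_1^2$ in $\C_+$, and $b(s)=-\hat f(2s)+O(\|f\|_1^3)$. So for data in the $L^1$ closure of $\mathcal U$ we have $\varrho_d=\varrho_s=0$, and $|b|\gtrsim c_0$ on $[\frac14,\frac12]$.

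For the solution with such data $f$, define
\[
W_t(f)=\big(e^{16i\xi^3}U_t-U_{t+1}\big)\,e^{i(16t\xi^3+\nu\log t)}\in L^2(I).
\]
For fixed $t$ this is continuous in $f\in L^1\cap L^2$. If $\|u-\urad\|_2\to0$ for some $\phi$, then
\[
W_t(f)\to P(f):=iA\sin(16\xi^3)\,e^{-i\phi}\qquad\text{in }L^2(I).
\]
By Theorem \ref{main} this holds for $f\in\mathcal U$, with $\phi$ given by \eqref{phi} and
\begin{equation}\label{argd}
\arg d(\xi)=\int_{-\xi}^\xi\frac{\nu(s)-\nu(\xi)}{s-\xi}\,ds-\nu(\xi)\log(2\xi).
\end{equation}

Fix $f\in\mathcal U$, and put $f_L=f+\alpha g(\cdot-L)$ with $\alpha=1/\log L$ and $L\to\infty$. We multiply the transfer matrices of the two pieces (see Appendix A). This shows that $a$ and $b$ change by $O(\alpha)$, and that $\nu$ changes by
\[
\tilde\nu(s)=-\frac\alpha\pi\Re\big(r(s)e^{2isL}\big)+O(\alpha^2),\qquad r(s)=\overline{\hat g(2s)}\,\frac{b(s)}{a(s)} .
\]
Also $\tilde\nu'=O(\alpha L)$. We insert $\tilde\nu$ in \eqref{argd}. The interval $(\xi-1/L,\xi)$ contributes $O(\alpha)$. On the remaining interval, the term $\tilde\nu(s)$ contributes $O(\alpha+\alpha^2\log L)$ after an integration by parts. The term $\tilde\nu(\xi)$ contributes $\tilde\nu(\xi)\log L+O(\alpha)$. Hence, uniformly on $I$,
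\[
P(f_L)=P(f)\exp\Big(-\frac{2i}\pi\Re\big(r(\xi)e^{2i\xi L}\big)\Big)+o(1).
\]
On $I$ both $|P(f)|$ and $|r|\le1$ are bounded below, independently of $f$. So there is a $c_1>0$, independent of $f\in\mathcal U$, such that $\|P(f_L)-P(f)\|_{L^2(I)}\ge c_1$ for all sufficiently large $L$.

Now define $f^0=c_0g$ and $f^{k+1}=(f^k)_{L_k}$ inductively. Given $f^k$, choose $t_k\ge k$ with $\|W_{t_k}(f^k)-P(f^k)\|_{L^2(I)}<c_1/4$. Then choose $L_k\ge\exp(2^k)$ so large that the new bump lies to the right of the support of $f^k$, that $f^{k+1}\in\mathcal U$, and that
\[
\|P(f^{k+1})-P(f^k)\|_{L^2(I)}\ge c_1,\qquad
\max_{j\le k}\|W_{t_j}(f^{k+1})-P(f^j)\|_{L^2(I)}<c_1/4 .
\]
The limit $u_0=\lim f^k$ exists in $L^1$ and in every $H^s$. It satisfies \eqref{decay} for $\kappa<2$, since $\sum(\log L_k)^{\kappa-2}<\infty$. Consecutive terms of the sequence $W_{t_k}(u_0)$ are at distance at least $c_1/2$, so $W_t(u_0)$ does not converge.

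(ii) Let $q_n$ be the value at $t=0$ of the solution of Lemma \ref{multi} with $B_n=\big(\frac{z-i/n}{z+i/n}\big)^n$ and $\gamma=1$. Then $\|q_n\|_2^2=4$. The trace formula for the energy \cite{FT} gives $\int(q_n'^2-q_n^4)=-\frac{16}3n^{-2}$. By the Gagliardo--Nirenberg inequality, $q_n$ is bounded in $H^1$.

Let $1\le x\le n^2$. The vector $m^--e^{2izx}m^+$ is bounded by $2$ and divisible by $B_n$. Hence $|m^-|\le2|B_n|+e^{-2x\Im z}$. For $|z|\ge2x^{-1/2}$ we have
\[
\log\frac1{|B_n(z)|}\le\frac{2\Im z}{|z-i/n|^2}\le2x\Im z .
\]
So $|m^-/B_n|\le3$ in this region, and $|m^-/B_n|\le1$ on $\R$. As $\eta\to\infty$, the semicircle $|z|=2x^{-1/2}$ has harmonic measure $O(x^{-1/2}/\eta)$ at $i\eta$. Therefore
\[
|m^-(i\eta)|\le|B_n(i\eta)|\exp(Cx^{-1/2}/\eta).
\]
We let $\eta\to\infty$ in \eqref{half} and obtain $\int_x^\infty q_n^2\lesssim x^{-1/2}$. The same argument with $m^+$ bounds the mass to the left of $-x$.

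So a subsequence of $q_n$ converges in $L^2$ to some $u_0\in H^1$ with $\int_{|x|>R}u_0^2\lesssim R^{-1/2}$. For this potential $a=\lim B_n=e^{-2i/z}$.
\end{proof}

\section{Appendix A}

We use the classical Lax pair for Schwartz solutions of \eqref{mkdv} \cite{W}. The matrix $Me^{-i\theta\sigma_3}$ solves a compatible system
\[
\partial_x\Psi=(-iz\sigma_3+uJ)\Psi,\qquad \partial_t\Psi=\mathcal P\Psi,
\]
where $\mathcal P$ is a traceless polynomial in $z$ that is skew-Hermitian for real $z$. For Schwartz solutions this gives the conservation of $a$ and the relation \eqref{jump}. It also gives \eqref{Phi}, with $\Phi$ the solution of the system that equals $I$ at $(x_0,0)$. We have to extend these facts to $L^2$.

\begin{proof}[Proof of Lemma \ref{basic}]
(a) The equations for $m^-$ are
\begin{equation}\label{volt}
m_1^-=1+\int_{-\infty}^xum_2^-\,dy,\qquad m_2^-=-\int_{-\infty}^xe^{2iz(x-y)}um_1^-\,dy .
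\end{equation}
By Young's inequality,
\[
\iint_{y'<y<x}e^{-2\eta(y-y')}|u(y)u(y')|\,dy'\,dy\le\frac1{2\eta}\int_{-\infty}^xu^2 .
\]
So the Volterra series for $m_1^-$ converges. Its sum is holomorphic in $z$ and continuous in $u\in L^2$. Since $\partial_x|m^-|^2=-4\eta|m_2^-|^2$, we have $0<|m^-|\le1$. The remaining bounds follow from \eqref{volt}, and the symmetry holds because $u$ is real. The column $m^+$ is treated in the same way.

(b) The conservation of $a$ follows from (a) and the continuity of the flow. Since $a=\lim_{x\to\infty}m_1^-$, and $2\eta e^{-2\eta y}1_{y>0}$ is an approximate identity, \eqref{volt} gives
\begin{equation}\label{ainf}
\lim_{\eta\to\infty}2\eta(1-a(i\eta))=\|u_0\|_2^2 .
\end{equation}
The canonical factorization of a function bounded by $1$ \cite[Ch.~II]{Ga} gives
\[
\log\frac1{|a(z)|}=c\Im z+\sum_j\log\Big|\frac{z-\bar z_j}{z-z_j}\Big|+\int_\R\frac{\Im z}{|s-z|^2}\,(\nu\,ds+d\mu_s),
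\]
with $c\ge0$. We put $z=i\eta$ and multiply by $2\eta$. By \eqref{ainf} and Fatou's lemma, $c=0$ and $\m$ is finite. Dominated convergence then gives the first formula in \eqref{trace}. Both sides of \eqref{fact} have the same modulus and tend to $1$ at $i\infty$, so they are equal, and $\m(\overline{\C_+})=\|u_0\|_2^2$. The second formula in \eqref{trace} follows by integrating the last display, where the $j$-th term has integral $2\pi\min(\eta,\Im z_j)$.

(c) For a bounded interval $I=[x_1,x_2]$ and $s\in\R$, let $Y$ be the propagator of $\psi'=(-is\sigma_3+uJ)\psi$ from $x_1$ to $x_2$. Define the transfer matrix
\[
T_I(s)=e^{isx_2\sigma_3}\,Y\,e^{-isx_1\sigma_3}=\begin{pmatrix}a^I&-\overline{b^I}\\ b^I&\overline{a^I}\end{pmatrix}\in SU(2).
\]
Here $a^I$ and $b^I$ are the coefficients of the potential $u1_I$, and $T_{[x_1,x_3]}=T_{[x_2,x_3]}T_{[x_1,x_2]}$. We apply Poisson's formula to $1-\Re a^I$ and use \eqref{ainf}. This gives
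\begin{equation}\label{planch}
\int_\R\|T_I-\mathrm{Id}\|^2\,ds=2\int_\R(1-\Re a^I)\,ds=\pi\int_Iu^2 .
\end{equation}
So $T_{[-R,x]}-\mathrm{Id}$ converges in $L^2(ds)$ as $R\to\infty$. The first column of $T_{[-R,x]}$ is $(m_1^-,e^{-2isx}m_2^-)^T$ for the potential $u1_{[-R,\infty)}$. By (a), these functions $m^-$ converge weakly on $\R$ to the one for $u$. Hence $|m^-|=1$ a.e., and likewise $|m^+|=1$.

If $u_n\to u$ in $L^2$, the corresponding $m^\pm$ converge weakly on $\R$. They and their limits have norm $1$ a.e., so they converge in $L^2_{loc}$. Thus $a$ and $b=e^{-2i\theta}\det(J\overline{m^+},m^-)$ converge in $L^2_{loc}$, and \eqref{jump} passes from Schwartz solutions to all solutions.

(d) Approximate $u_0$ by Schwartz data, with corresponding functions $a_n$ and $\Phi_n$. By \eqref{Phi},
\[
\|\Phi_n(z)\|\le2e^{|\Im(\theta-zx_0)|}/|a_n(z)|\qquad\text{in }\C_+ .
\]
Also $\|\Phi_n(\bar z)\|=\|\Phi_n(z)\|$. By \eqref{trace}, the subharmonic functions $\log^+\|\Phi_n\|$ are bounded in $L^1_{loc}(\C)$, and therefore locally uniformly. Any limit point of $\Phi_n$ has the required properties.

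(e) Let $T=\lim_{R\to\infty}T_{[-R,R]}$ at $t=0$. Its first column is $(a,b)^T$. By \eqref{planch} and \eqref{decay},
\[
\|T-T_{[-R,R]}\|_{L^2(\R)}\lesssim\|u_0\|_{L^2(|x|>R)}\lesssim(\log R)^{-\kappa/2}.
\]
Since the propagator is unitary, $\|\partial_sT_{[-R,R]}\|\le4R$. The choice $R=|h|^{-1/2}$ gives \eqref{mod}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} D.~Bilman and R.~Buckingham. Large-order asymptotics for multiple-pole solitons of the focusing nonlinear Schr\"odinger equation. {\em J. Nonlinear Sci.}, 29:2185--2229, 2019.

\bibitem{BLM} D.~Bilman, L.~Ling, and P.~D. Miller. Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy. {\em Duke Math. J.}, 169:671--760, 2020.

\bibitem{BM} D.~Bilman and P.~D. Miller. A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation. {\em Comm. Pure Appl. Math.}, 72:1722--1805, 2019.

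\bibitem{BJM} M.~Borghese, R.~Jenkins, and K.~D. T.-R. McLaughlin. Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35:887--920, 2018.

\bibitem{CL} G.~Chen and J.~Liu. Soliton resolution for the focusing modified KdV equation. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 38:2005--2071, 2021.

\bibitem{CP} S.~Cuccagna and D.~E. Pelinovsky. The asymptotic stability of solitons in the cubic NLS equation on the line. {\em Appl. Anal.}, 93:791--822, 2014.

\bibitem{DZ} P.~Deift and X.~Zhou. A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation. {\em Ann. of Math.}, 137:295--368, 1993.

\bibitem{FT} L.~D. Faddeev and L.~A. Takhtajan. {\em Hamiltonian Methods in the Theory of Solitons}. Springer, Berlin, 1987.

\bibitem{FLP} G.~Fonseca, F.~Linares, and G.~Ponce. On persistence properties in fractional weighted spaces. {\em Proc. Amer. Math. Soc.}, 143:5353--5367, 2015.

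\bibitem{Ga} J.~B. Garnett. {\em Bounded Analytic Functions}. Academic Press, New York, 1981.

\bibitem{GPR} P.~Germain, F.~Pusateri, and F.~Rousset. Asymptotic stability of solitons for mKdV. {\em Adv. Math.}, 299:272--330, 2016.

\bibitem{Guo} Z.~Guo. Global well-posedness of Korteweg--de Vries equation in $H^{-3/4}(\R)$. {\em J. Math. Pures Appl.}, 91:583--597, 2009.

\bibitem{HG} B.~Harrop-Griffiths. Long time behavior of solutions to the mKdV. {\em Comm. Partial Differential Equations}, 41:282--317, 2016.

\bibitem{HKV} B.~Harrop-Griffiths, R.~Killip, and M.~Vi\c{s}an. Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$. {\em Forum Math. Pi}, 12:e6, 2024.

\bibitem{HN} N.~Hayashi and P.~Naumkin. On the modified Korteweg--de Vries equation. {\em Math. Phys. Anal. Geom.}, 4:197--227, 2001.

\bibitem{ILP} P.~Isaza, F.~Linares, and G.~Ponce. On decay properties of solutions of the $k$-generalized KdV equation. {\em Comm. Math. Phys.}, 324:129--146, 2013.

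\bibitem{I} A.~R. Its. Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations. {\em Soviet Math. Dokl.}, 24:452--456, 1981.

\bibitem{Ka} T.~Kato. On the Cauchy problem for the (generalized) Korteweg--de Vries equation. In {\em Studies in Applied Mathematics}, Adv. Math. Suppl. Stud. 8, pages 93--128. Academic Press, New York, 1983.

\bibitem{KPV} C.~Kenig, G.~Ponce, and L.~Vega. Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle. {\em Comm. Pure Appl. Math.}, 46:527--620, 1993.

\bibitem{Kish} N.~Kishimoto. Well-posedness of the Cauchy problem for the Korteweg--de Vries equation at the critical regularity. {\em Differential Integral Equations}, 22:447--464, 2009.

\bibitem{KT} H.~Koch and D.~Tataru. Multisolitons for the cubic NLS in 1-d and their stability. {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 140:155--270, 2024.

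\bibitem{N} J.~Nahas. A decay property of solutions to the $k$-generalized KdV equation. arXiv:1010.5001, 2010.

\bibitem{Ts} Y.-J. Tsai. {\em $SU(2)$ Non-linear Fourier Transform}. PhD thesis, University of California, Los Angeles, 2005.

\bibitem{W} M.~Wadati. The modified Korteweg--de Vries equation. {\em J. Phys. Soc. Japan}, 34:1289--1296, 1973.

\bibitem{WO} M.~Wadati and K.~Ohkuma. Multiple-pole solutions of the modified Korteweg--de Vries equation. {\em J. Phys. Soc. Japan}, 51:2029--2035, 1982.

\bibitem{WW} E.~T. Whittaker and G.~N. Watson. {\em A Course of Modern Analysis}. Cambridge University Press, fourth edition, 1927.

\bibitem{ZM} V.~E. Zakharov and S.~V. Manakov. Asymptotic behavior of non-linear wave systems integrated by the inverse scattering method. {\em Soviet Phys. JETP}, 44:106--112, 1976.

\bibitem{ZS} V.~E. Zakharov and A.~B. Shabat. Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. {\em Soviet Phys. JETP}, 34:62--69, 1972.

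\bibitem{Z} X.~Zhou. Direct and inverse scattering transforms with arbitrary spectral singularities. {\em Comm. Pure Appl. Math.}, 42:895--938, 1989.

\end{thebibliography}
\end{document}
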